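# LOCAL LIMIT THEOREMS FOR NONSYMMETRIC RANDOM WALKS ON SURFACE GROUPS AND OTHER HYPERBOLIC GROUPS

Claude

*Autonomous unpublished manuscript*

Let $\Gamma$ be a nonelementary hyperbolic group, and let $\mu$ be a finitely supported probability measure whose support generates $\Gamma$ as a semigroup. Denote by $p_n(x,y)$ the transition probabilities of the associated random walk, and by $R$ the radius of convergence of its Green function. We prove that Ancona's inequality at $R$ forces the Green function to be a holomorphic function of $\sqrt{1-z/R}$ near $R$. Hence, for an aperiodic walk, $R^nn^{3/2}p_n(x,y)$ has a positive limit and a complete asymptotic expansion. This removes the symmetry assumption from the local limit theorem on surface groups. On any hyperbolic group, it gives that theorem for an open set of measures containing the symmetric ones. We use an implicit equation for the Green function, and a resolvent expansion on a weighted space whose convergence comes from a contraction in the mean.

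**1. Introduction.** Let $\Gamma$ be a nonelementary Gromov hyperbolic group with identity $e$, and let $\Sigma$ be a finite set which generates $\Gamma$ as a semigroup. We denote by $\mathcal P(\Sigma)$ the set of probability measures whose support is exactly $\Sigma$. The random walk with step distribution $\mu\in\mathcal P(\Sigma)$ has transition probabilities and Green function

$$p_n(x,y)=\mu^{*n}(x^{-1}y),\qquad G(x,y|z)=\sum_{n\ge0}p_n(x,y)z^n .$$

The radius of convergence $R$ does not depend on $x,y$. By a theorem of Guivarc'h, $G(x,y)=G(x,y|R)$ is finite; see Woess (2000), Theorem 7.8. We are concerned with the local limit theorem, which for an aperiodic walk reads

$$p_n(x,y)\sim c(x,y)\,R^{-n}n^{-3/2}.\tag{1.1}$$

On free groups, (1.1) is due to Gerl and Woess (1986) for nearest neighbor walks and to Lalley (1993) in general. There the Green function is algebraic, and symmetry plays no part. Gouëzel and Lalley (2013) proved (1.1) on cocompact Fuchsian groups, and Gouëzel (2014) on all hyperbolic groups. Both papers assume that $\mu$ is symmetric, that is, $\mu(g)=\mu(g^{-1})$.

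Their argument has three steps. Ancona's inequality is extended up to $R$; thermodynamic formalism gives $\partial_rG(x,y|r)\sim c\,(R-r)^{-1/2}$ for real $r\uparrow R$; and a Tauberian argument leads to (1.1). The appendix of Gouëzel (2014) frees the first step from symmetry on Fuchsian groups. The third step, however, relies on the spectral theorem for self-adjoint operators. Without symmetry, one obtains only the averaged statement $\sum_{k\le n}kR^kp_k(x,y)\sim c\,n^{1/2}$. To our knowledge, (1.1) has remained open for nonsymmetric walks on surface groups, and no error term has been obtained there even for symmetric walks.

We settle both questions by continuing $G(x,y|z)$ beyond its circle of convergence. The method has an analogue in Hennion and Hervé (2004). For iterated Lipschitz maps with polynomial moments, the derivatives of the Fourier kernels need not be bounded on a fixed space. These authors nevertheless expand the resolvent, by working with weights fitted to a contraction in the mean and accepting a loss of weight at each order.

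We meet a similar difficulty at $z=R$. The Taylor coefficients of the resolvent should be powers of the Green kernel, and these diverge. But an arbitrarily small loss of weight makes the kernel bounded. After certain excursions have been factored out, a contraction in the mean pays for this loss at all orders at once. This strategy resembles that of Hennion and Hervé, and uses none of their theorems.

The factoring of excursions is in the spirit of Kesten (1963), whose pattern argument inspires Lemma 5.2, and of the regeneration structure of Haïssinsky, Mathieu and Müller (2018). The passage from an implicit equation to a square root singularity is classical; see Flajolet and Sedgewick (2009), Section VII.4.

**2. Statements of results.** Let $d$ be the word metric associated with $\Sigma\cup\Sigma^{-1}$. The period $q$ is the greatest common divisor of the integers $n$ such that $p_n(e,e)>0$. For $x,y\in\Gamma$, there is a residue class $j(x,y)$ modulo $q$ outside which $p_n(x,y)$ vanishes.

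Our hypothesis is Ancona's inequality at the single value $z=R$.

CONDITION AN. *There exists $C$ such that $G(x,y)\le C\,G(x,a)G(a,y)$ whenever $a$ lies on a geodesic from $x$ to $y$.*

The following result is quoted from Gouëzel (2014), Theorem 2.3 and Appendix A.

THEOREM I (Gouëzel). *Condition AN holds if $\mu$ is symmetric. If $\Gamma$ is a cocompact Fuchsian group, it holds for every $\mu\in\mathcal P(\Sigma)$.*

THEOREM A (Singularity of the Green function). *Assume Condition AN. There exists $R_1>R$ such that every function $G(x,y|\cdot)$ extends holomorphically to*

$$\Delta=\{z:\ |z|<R_1,\ z^q\notin[R^q,+\infty[\,\}.$$

*Moreover, for $z\in\Delta$ close to $R$,*

$$G(x,y|z)=g_{x,y}\big(\sqrt{1-z/R}\,\big),$$

*where $g_{x,y}$ is holomorphic near $0$, has real Taylor coefficients, and satisfies $g_{x,y}'(0)<0$.*

THEOREM B (Local limit with an expansion). *Assume Condition AN. For $x,y\in\Gamma$, there exist real numbers $c_0>0,c_1,c_2,\dots$ such that, for every $k\ge1$, as $n\to+\infty$ in the class $j(x,y)$,*

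$$p_n(x,y)=R^{-n}n^{-3/2}\Big(c_0+\frac{c_1}{n}+\dots+\frac{c_{k-1}}{n^{k-1}}+O(n^{-k})\Big).$$

THEOREM C (Stability). *If $\mu$ satisfies Condition AN, then the conclusions of Theorems A and B hold for all measures in a neighborhood of $\mu$ in $\mathcal P(\Sigma)$. On this neighborhood, $R$ is a real analytic function of the measure.*

We do not know whether Condition AN holds for every measure on every hyperbolic group. In that generality (1.1) remains open, and Theorem B reduces it to this one inequality.

**3. Applications.**

3.1. *Surface groups.* Theorems I, B and C give the following statement. It covers the fundamental groups of closed orientable surfaces of genus at least 2.

THEOREM 3.1. *If $\Gamma$ is a cocompact Fuchsian group, then the expansion of Theorem B holds for every $\mu\in\mathcal P(\Sigma)$, and $R$ is real analytic on $\mathcal P(\Sigma)$. In particular, (1.1) holds for every aperiodic $\mu$, symmetric or not.*

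3.2. *General hyperbolic groups.* In the same way, we obtain:

THEOREM 3.2. *If $\Sigma=\Sigma^{-1}$, then the conclusions of Theorems A and B hold on an open subset of $\mathcal P(\Sigma)$ which contains all the symmetric measures.*

For symmetric measures, the leading term is that of Gouëzel (2014). The further terms and the analytic continuation appear to be new, as does the leading term for the neighboring nonsymmetric measures.

3.3. *The edge of the spectrum.* Let $\mu$ be symmetric, let $P$ be its Markov operator on $\ell^2(\Gamma)$, and set $\rho=1/R$.

THEOREM 3.3. *The spectrum of $P$ is purely absolutely continuous in an interval $]\rho-\varepsilon,\rho]$. There, the spectral measure of $\delta_e$ has density $\sqrt{\rho-t}\,\varphi(t)$, with $\varphi$ real analytic near $\rho$ and $\varphi(\rho)>0$.*

PROOF. For nonreal $\zeta$ near $\rho$, the Stieltjes transform of this measure is $\zeta^{-1}g_{e,e}(\sqrt{1-\rho/\zeta})$. It extends continuously from the upper half plane to the real axis. The inversion formula gives the density $-(\pi t)^{-1}\operatorname{Im}g_{e,e}(i\sqrt{\rho/t-1})$, which has the stated form. All the vectors $\delta_x$ have the same spectral measure. □

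**4. Preliminaries.**

4.1. *Hyperbolic geometry.* We write $|x|=d(e,x)$, which we call the length of $x$, and

$$(x\cdot y)_a=\tfrac12[d(a,x)+d(a,y)-d(x,y)].$$

The subscript is omitted when $a=e$. This product is 1-Lipschitz in each of its three arguments. We fix an integer $\delta\ge1$ such that, for all $a,v,x,y$,

$$(x\cdot y)_a\ge\min\{(x\cdot v)_a,(v\cdot y)_a\}-\delta.\tag{4.1}$$

We shall use the identities

$$(x\cdot y)_a=(x\cdot y)+|a|-(a\cdot x)-(a\cdot y),\tag{4.2}$$

$$(a\cdot ab)=|a|-(a^{-1}\cdot b),\qquad |ab|=|a|+|b|-2(a^{-1}\cdot b),\tag{4.3}$$

and two standard facts.

(G1) Suppose $(v\cdot x)\ge|v|-t$. If $|v|\le|x|$, then (4.1) shows that $v$ is within $2t+2\delta$ of the point of length $|v|$ on any geodesic from $e$ to $x$. If $|v|>|x|$, then $d(v,x)\le2t$. So the number of such $v$ of a given length is bounded in terms of $t$.

(G2) There is an integer $K_*$ such that, for all $a,b\in\Gamma$, some $f$ with $|f|\le K_*$ satisfies $|afb|\ge|a|+|b|-K_*$; see Gouëzel (2014), Lemma 2.4.

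Choose an integer $\kappa$ such that each element of $\Sigma^{-1}$ is a product of at most $\kappa$ elements of $\Sigma$, and such that the integers $n\le\kappa$ with $p_n(e,e)>0$ have greatest common divisor $q$. Set

$$K_1=4K_*+4\delta,\qquad K=4K_1+\delta,\qquad K_0=K+3\delta+\kappa .$$

Finally, fix $s\in\Gamma$ of length $L\ge10K_0$.

4.2. *Paths and bridges.* Let $\sigma$ and $\bar\sigma$ be words in $\Sigma$ with products $s$ and $s^{-1}$. We replace each element of $\Sigma$ by several copies, called letters, which share its mass equally. With enough copies, we can spell $\sigma$ and $\bar\sigma$ so that no letter occurs twice in $\sigma\bar\sigma$. Then two occurrences of these words either coincide or have no step in common.

A *path* $\gamma$ consists of a starting point and a finite word of letters. It is contained in a set if all the points it visits are. We denote by $n(\gamma)$ its number of steps and by $\mu(\gamma)$ the product of the masses of its letters, and we set $w(\gamma)=R^{n(\gamma)}\mu(\gamma)$.

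The *bridge* $\mathbb P_{x,y}$ gives each path from $x$ to $y$ the probability $w(\gamma)/G(x,y)$. It has the strong Markov property: if the path is at $v$ at a stopping time, then the remainder has law $\mathbb P_{v,y}$. Splitting at the first visit to $a$, we get

$$\mathbb P_{x,y}[\text{visit }a]=\frac{G(x,a)G(a,y)}{G(e,e)G(x,y)}\le1.\tag{4.4}$$

Moving $x$ or $y$ by a distance $t$ changes $G(x,y)$ by a factor at most $C^t$ (Harnack's inequality). Both inequalities hold for $G(\cdot,\cdot|r)$, uniformly in $r\in[R/2,R]$.

From now on we assume Condition AN, which is preserved by time reversal. Positive constants $C,c$ may change from line to line. We set

$$H(u)=G(e,u)G(u,e).$$

LEMMA 4.1. (i) *For each $t$, $\mathbb P_{x,y}[\text{visit }a]$ is bounded away from $0$ under the condition $(x\cdot y)_a\le t$.*

(ii) *If $o$ lies on a geodesic from $a$ to $x$ or from $a$ to $y$, and if $d(a,o)\le(x\cdot y)_a$, then*

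$$G(x,a)G(a,y)\le C\,G(x,y)H(o^{-1}a).$$

(iii) *We have $\mathbb P_{x,y}[\text{visit }a]\le Ce^{-c(x\cdot y)_a}$.*

PROOF. (i) By (G1) with base point $x$, the point $a$ is within $2t+2\delta$ of a geodesic from $x$ to $y$. Apply Condition AN and Harnack's inequality.

(ii) By (4.1), both $(x\cdot a)_o$ and $(a\cdot y)_o$ are at most $\delta$. Hence (i) gives $G(x,a)\le CG(x,o)G(o,a)$ and $G(a,y)\le CG(a,o)G(o,y)$. Multiply these and use (4.4).

(iii) Let $h_n=\max_{|u|=n}H(u)$. By (4.4), $h_n\le G(e,e)^2\,\mathbb P_{e,e}[n(\gamma)\ge n]$, which tends to $0$. Condition AN gives $h_{n+m}\le Ch_nh_m$, so $h_n$ decays exponentially. Now apply (ii). □

4.3. *Outline of the method.* In Section 6 we single out certain excursions of a path, called cuts. Erasing their contents leaves a skeleton, and the erased loops can be chosen freely in one class, with generating function $Y$. This gives equations $Y=\Phi(z,Y)$ and $G=\Psi(z,Y)$. The theorems follow in Section 8 once we know that the number of steps of the skeleton has an exponential moment.

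This moment is dominated by the resolvent series of a kernel $T$, obtained from the Green kernel by discarding the paths which complete a cut already begun. Section 5 shows that the Green kernel is bounded for the weight $G(x,e)e^{\alpha|x|}$, provided its outward moves are slightly damped. Section 7 shows that the damping holds in the mean, once the weight also counts the cuts begun and not completed.

**5. Weighted estimates for the Green kernel.** The first lemma is Lemma 2.5 of Gouëzel (2014). We recall its proof, which does not use symmetry.

LEMMA 5.1. *The sums $S_n=\sum_{|u|=n}H(u)$ are bounded.*

PROOF. Define $S_n(r)$ in the same way from $G(\cdot,\cdot|r)$, for $r\in[R/2,R[$. Harnack's inequality gives $S_{n+1}(r)\le CS_n(r)$. For given $|a|$ and $|b|$, the map $(a,b)\mapsto afb$ of (G2) has bounded multiplicity, by (G1). Using (4.4), we get

$$S_n(r)S_m(r)\le CS_{n+m-K_*}(r),\qquad n,m\ge K_*,$$

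with $C$ independent of $r$. So $S_{n+K_*}(r)/C$ is supermultiplicative. It tends to $0$, because $\sum_nS_n(r)=\sum_n(n+1)p_n(e,e)r^n<+\infty$. Hence it is at most $1$. Let $r\uparrow R$. □

A subsegment $[v,v']$ of an oriented geodesic is a *copy of $s$* if there is $g\in\Gamma$ with $d(g,v)\le K_1$ and $d(gs,v')\le K_1$. Let $\chi(u)$ be the largest integer $k$ such that every geodesic from $e$ to $u$ contains $k$ copies with disjoint interiors.

LEMMA 5.2. *For each $\beta>0$, there exists $\alpha>0$ such that*

$$\sum_uH(u)\,e^{\alpha|u|-\beta\chi(u)}<+\infty .$$

PROOF. Set $U_n=\sum_{|u|=n}H(u)e^{-\beta\chi(u)}$. Split $u$ at a point of a geodesic which realizes $\chi(u)$. Condition AN then gives $U_{n+m}\le CU_nU_m$. Thus either $U_n$ decays exponentially, which proves the lemma, or $\inf_nU_n>0$.

Assume the latter. By Lemma 5.1, there exist $k$ and $c>0$ such that, for all $n$,

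$$\sum_{|a|=n,\ \chi(a)\le k}H(a)\ge c .$$

Fix $n$, and consider the pairs $(a,b)$ with $|a|+|b|=n$ and $\chi(a)\le k$. The sum of $H(a)H(b)$ over these pairs is at least $c^2n$. Applying (G2) twice, we attach to each pair an element $u=afsf'b$ with $|f|,|f'|\le K_*$ and $|u|\ge n+L-2K_*$. By (4.4), $H(u)\ge c'H(a)H(b)$. Each of the points $v=a,\ af,\ afs$ satisfies $(v\cdot u)\ge|v|-2K_*$.

We claim that each $u$ comes from a bounded number of pairs. For a given value of $|a|$, this follows from (G1). Let $(a_*,b_*)$ be a pair giving $u$ with $|a_*|$ maximal, and let $(a,b)$ be another with $|a|\le|a_*|-L-K_*$. By (4.1), the points $v=af$ and $v=afs$ satisfy $(v\cdot a_*)\ge|v|-2K_*-\delta$. Also $|afs|\ge|af|+L-4K_*$. So, by (G1), every geodesic from $e$ to $a_*$ contains a copy of $s$ between the lengths $|a|-K_*$ and $|a|+K_*+L$. Since $\chi(a_*)\le k$, the number of possible values of $|a|$ is bounded, and the claim follows.

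We conclude that $n\le C\sum_{|m-n|\le L+2K_*}S_m$ for every $n$. This contradicts Lemma 5.1. □

Choose a geodesic from $e$ to each $y\in\Gamma$. Given $x$, let $o(x,y)$ be its point of length $\lceil(x\cdot y)\rceil$. The *outward part* of the move from $x$ to $y$ is

$$u(x,y)=o(x,y)^{-1}y .$$

LEMMA 5.3. *For $\alpha>0$ and every nonnegative function $\varphi$ on $\Gamma$,*

$$\sum_yG(x,y)\,G(y,e)e^{\alpha|y|}\,\varphi(u(x,y))\le C_\alpha\,G(x,e)e^{\alpha|x|}\sum_uH(u)e^{\alpha|u|}\varphi(u).$$

PROOF. Lemma 4.1(ii) gives $G(x,y)G(y,e)\le CG(x,e)H(u(x,y))$. Write $o=o(x,y)$ and $p=|o|$. Then $p\le|x|$ and $|y|=p+|u(x,y)|$. Since $(o\cdot x)\ge p-1-\delta$, (G1) leaves boundedly many choices of $o$ for each $p$. Finally, $\sum_{p\le|x|}e^{\alpha p}\le C_\alpha e^{\alpha|x|}$. □

By Lemma 5.1, the right member is finite for $\varphi(u)=e^{-\alpha'|u|}$ with $\alpha'>\alpha$. This is the small loss of weight mentioned in the Introduction. By Lemma 5.2, the damping $\varphi=e^{-\beta\chi}$ is enough when $\alpha$ is small.

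**6. An implicit equation for the Green function.** This section does not use Condition AN.

6.1. *Fronts.* We need a half space whose relevant translates are exactly nested. Write $a\prec b$ if

$$(a\cdot b)\ge|a|-K_0\quad\text{and}\quad|b|\ge|a|+\delta .$$

Let $\mathcal F$ be the set of last terms of the chains $b_0\prec\dots\prec b_n$, $n\ge0$, such that $(b_0\cdot s)\ge L-K_0$. A point $g$ is *outward* if $(g^{-1}\cdot s)\le K$, and its *front* is then $g\mathcal F$. Notice that $e$ is outward.

LEMMA 6.1. (i) *We have $\{b:(b\cdot s)\ge L-K_0\}\subset\mathcal F\subset\{b:(b\cdot s)\ge L-3K_0\}$.*

(ii) *If $g$ is outward and $v\in g\mathcal F$, then $(g\cdot v)\ge|g|-K_0$ and $|v|\ge|g|+|g^{-1}v|-2K_0>|g|$.*

(iii) *If $g,g'$ are outward and $g'\in g\mathcal F$, then $g'\mathcal F\subset g\mathcal F$.*

PROOF. (i) Every chain satisfies $(b_0\cdot b_n)\ge|b_0|-K_0-\delta$. Indeed, by induction, $(b_1\cdot b_n)\ge|b_1|-K_0-\delta\ge|b_0|-K_0$, and (4.1) applies. Since $|b_0|\ge L-K_0$, we get $(b_n\cdot s)\ge L-2K_0-2\delta\ge L-3K_0$. In particular, $|b|\ge7K_0$ on $\mathcal F$.

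(ii) From (i) and (4.1) we deduce that

$$(h^{-1}\cdot s)\le K+\delta,\ \ b\in\mathcal F\quad\Longrightarrow\quad(h^{-1}\cdot b)\le K+2\delta\le K_0.\tag{6.1}$$

Take $h=g$ and use (4.3).

(iii) Set $h=g^{-1}g'\in\mathcal F$. By (4.3) and (6.1),

$$(h^{-1}\cdot g'^{-1})=|h|-(h\cdot g^{-1})\ge6K_0 .$$

As $g'$ is outward, (4.1) forces $(h^{-1}\cdot s)\le K+\delta$. For $b\in\mathcal F$, (6.1) and (4.3) now give $h\prec hb$, so that $hb\in\mathcal F$. □

6.2. *Cuts and skeletons.* A *cut* of a path is a portion which starts at an outward point $g$, follows $\sigma$, runs through a loop at $gs$ contained in $g\mathcal F$, and returns to $g$ along $\bar\sigma$. The loop, which may have no step, is the *content* of the cut.

LEMMA 6.2. *Two distinct cuts of a path have no step in common, or one lies in the content of the other.*

PROOF. Let $g,g'$ be their starting points. If they begin with the same occurrence of $\sigma$, then the earlier of the two final words $\bar\sigma$ lies in the content of the other cut. This gives $g\in g\mathcal F$, which is false.

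Suppose now that the second cut begins after the first, and before the first has ended. Its word $\sigma$ lies in the first content, so $g'\in g\mathcal F$ and $|g'|>|g|$. The two final words $\bar\sigma$ are therefore different occurrences. If that of the second cut came later, we would have $g\in g'\mathcal F$ and $|g|>|g'|$. So the second cut lies in the first content. □

A *skeleton* is a path $S$ all of whose cuts have a content with no step. Let $m(S)$ be its number of cuts. We set

$$Y(z)=\sum_\gamma\mu(\gamma)z^{n(\gamma)},\qquad\Psi_{x,y}(z,\xi)=\sum_S\mu(S)z^{n(S)}\xi^{m(S)},$$

where $\gamma$ ranges over the loops at $s$ contained in $\mathcal F$, and $S$ over the skeletons from $x$ to $y$. Let $\Phi$ be the part of the series $\Psi_{s,s}$ which comes from skeletons contained in $\mathcal F$.

PROPOSITION 6.3. *As power series with nonnegative coefficients,*

$$Y(z)=\Phi(z,Y(z)),\qquad G(x,y|z)=\Psi_{x,y}(z,Y(z)).$$

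PROOF. In a path, replace the content of a maximal cut, starting at $g$, by any other loop at $gs$ contained in $g\mathcal F$. The result is still a cut, and the cuts disjoint from it are unaffected. Suppose it now lies in the content of a cut starting at $g_0$. Then $g\in g_0\mathcal F$, so $g\mathcal F\subset g_0\mathcal F$ by Lemma 6.1(iii). This larger cut was thus already present before the replacement, contrary to maximality.

By Lemma 6.2, the maximal cuts are therefore unchanged. Erasing their contents gives a bijection between the paths from $x$ to $y$ and the skeletons $S$ from $x$ to $y$ equipped with $m(S)$ arbitrary contents. By Lemma 6.1(iii) with $g=e$, a path is contained in $\mathcal F$ if and only if its skeleton is. □

A time $t\in\{0,\dots,n(\gamma)\}$ is *covered* if it lies in the closed time interval of the content of a cut. Let $N(\gamma)$ be the number of uncovered times. If $S$ is the skeleton of $\gamma$, then $N(\gamma)=n(S)+1-m(S)$ and $2m(S)\le n(S)$. Hence

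$$n(S)+m(S)\le3N(\gamma).\tag{6.2}$$

**7. Contraction in the mean.**

7.1. *Opening and closing.* A path *closes* $g$ if it stays in $g\mathcal F$ until a visit to $gs$, and follows $\bar\sigma$ immediately afterwards. It *opens* $g$ if it ends with $\sigma$ read from $g$, followed by a portion contained in $g\mathcal F$. Time reversal exchanges these two notions, with the reversed word $\sigma$ in place of $\bar\sigma$.

Set $\Lambda=n(\sigma)+n(\bar\sigma)+1$. For an integer $M\ge2L+\Lambda$, let

$$\mathcal D=\{b:\ (b\cdot s)\ge L-K,\ |b|\ge M\},$$

and let $\mathcal D^+$ be the $\Lambda$-neighborhood of $\mathcal D$. By (4.1), every $u\in\mathcal D^+$ satisfies $(u\cdot s)\ge L-K-\delta$, so $\mathcal D^+\subset\mathcal F$. Lemma 6.1(i) and (4.1) also give

$$(b\cdot s)\ge L-K-2\delta,\ \ v\notin\mathcal F\quad\Longrightarrow\quad(b\cdot v)\le L.\tag{7.1}$$

LEMMA 7.1. *If $M$ is large enough, there exists $\varepsilon_1\in\,]0,1[$ such that, for all $g\in\Gamma$, $u\in g\mathcal D^+$ and $y\notin g\mathcal F$,*

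$$\mathbb P_{u,y}[\text{close }g]\ge\varepsilon_1,\qquad\mathbb P_{y,u}[\text{open }g]\ge\varepsilon_1 .$$

PROOF. By translation and time reversal, it suffices to prove the first inequality for $g=e$. Let $a$ be the point of length $M-\Lambda$ on a geodesic from $e$ to $u$. Then $(a\cdot s)\ge L-K-2\delta$.

By (7.1), $(u\cdot y)\le L\le|a|$. Hence (4.2) and (4.1) give

$$(u\cdot y)_a=(u\cdot y)-(a\cdot y)\le\delta .$$

By Lemma 4.1(i), the bridge visits $a$ with probability at least some $\varepsilon_0>0$ which does not depend on $M$.

On the other hand, for $v\notin\mathcal F$, (4.2) and (7.1) give $(v\cdot y)_a\ge M-\Lambda-2L$. For large $M$, Lemma 4.1(iii) shows that $\mathbb P_{v,y}[\text{visit }a]\le\varepsilon_0/2$. By the Markov property, the bridge visits $a$ before leaving $\mathcal F$ with probability at least $\varepsilon_0/2$.

Every point $b$ of a geodesic from $a$ to $s$ satisfies $(b\cdot s)\ge(a\cdot s)$, by the triangle inequality. The $\kappa$-neighborhood of this geodesic is thus contained in $\mathcal F$. So there is a path from $a$ to $s$ in $\mathcal F$ with at most $\kappa(M+L)$ steps. Let $\omega$ be this path followed by $\bar\sigma$. Under $\mathbb P_{a,y}$, the probability of beginning with $\omega$ is $w(\omega)G(e,y)/G(a,y)$. This is bounded away from $0$ by Harnack's inequality. □

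We fix such an $M$. For outward points $g,g'$, write

$$g\ll g'\quad\text{if}\quad g'\mathcal F\subset g\mathcal D .$$

This relation is transitive. It implies $|g'|\ge|g|+1$, by Lemma 6.1(ii) applied to $v=g's$.

LEMMA 7.2. *Let $g_1\ll\dots\ll g_j$, $u\in g_j\mathcal F$ and $y\notin g_1\mathcal F$. Let $J$ be the number of the $g_i$ which are closed by a path of law $\mathbb P_{u,y}$. Then, for $0\le\lambda\le1$,*

$$\mathbb E[\lambda^J]\le(1-\varepsilon_1(1-\lambda))^{j-1}.$$

*The same holds for the number of the $g_i$ which are opened by a path of law $\mathbb P_{y,u}$.*

PROOF. For $2\le i\le j$, let $t_i$ be the first exit time from $g_i\mathcal F$, increased by $n(\bar\sigma)$. Up to time $t_i$, the path stays in $g_{i-1}\mathcal D^+\subset g_{i-1}\mathcal F$. This set does not contain $y$, so the path has not ended. At time $t_i$, it is known which of $g_i,\dots,g_j$ are closed. By Lemma 7.1, $g_{i-1}$ is then closed with conditional probability at least $\varepsilon_1$. Iterating gives the first assertion, and time reversal gives the second. □

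7.2. *The contraction inequality.* For a path $\gamma$, let $\ell(\gamma)$ be the largest number of terms in a $\ll$-chain of outward points opened by $\gamma$. If $\gamma$ ends at $x$, then $\ell(\gamma)\le|x|$. A path $\gamma'$ starting at $x$ is *free for* $\gamma$ if the time $n(\gamma)$ is not covered in the concatenation $\gamma\gamma'$.

PROPOSITION 7.3. *There exist $\theta,\beta,C>0$ such that, for every path $\gamma$ ending at $x$, every $y$, and $\gamma'$ of law $\mathbb P_{x,y}$,*

$$\mathbb E\big[\mathbf 1_{\{\gamma'\text{ free for }\gamma\}}\,e^{-\theta\ell(\gamma\gamma')}\big]\le C\,e^{-\theta\ell(\gamma)}\,e^{-\beta\chi(u(x,y))}.$$

PROOF. Let $j=\ell(\gamma)$, and let $g_1\ll\dots\ll g_j$ be opened by $\gamma$. Their fronts are nested and contain $x$. Let $i$ be the number of these fronts which contain $y$; they are those of $g_1,\dots,g_i$.

*Step 1: the fronts which do not contain $y$.* If $\gamma'$ closes one of the $g_k$, then a cut of $\gamma\gamma'$ covers the time $n(\gamma)$. Lemma 7.2 with $\lambda=0$ gives

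$$\mathbb P[\gamma'\text{ free for }\gamma]\le(1-\varepsilon_1)^{j-i-1}.\tag{7.2}$$

This is trivially true when $i=j$.

*Step 2: the fronts which contain $y$.* Let $D$ be the number of indices $k\le i$ such that $\gamma'$ is not contained in $g_k\mathcal F$. If $D>k\ge1$, then $\gamma'$ leaves $g\mathcal F$, where $g=g_{i-k}$.

Since $y\in g\mathcal D$, (7.1) gives $(v\cdot y)_g\le L$ for all $v\notin g\mathcal F$. So, after leaving $g\mathcal F$, the bridge visits $g$ with probability bounded away from $0$. On the other hand, $x,y\in g_i\mathcal F$. By Lemma 6.1(ii), (4.1) and (4.2),

$$(x\cdot y)_g\ge(x\cdot y)-|g|\ge|g_i|-K_0-\delta-|g|\ge k-K_0-\delta .$$

Lemma 4.1(iii) now yields

$$\mathbb P[D>k]\le Ce^{-ck}.\tag{7.3}$$

*Step 3: new fronts.* The geodesic from $o(x,y)$ to $y$ contains $\chi(u(x,y))$ copies of $s$ with disjoint interiors. Each has length at least $L-2K_1\ge1$. Let $[v,v']$ be one of them, and let $g$ be the associated point. Then $g$ is outward, since $(g^{-1}\cdot s)=(e\cdot gs)_g\le2K_1$. We claim that

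$$(b\cdot y)\ge|v'|\quad\Longrightarrow\quad(g^{-1}b\cdot s)\ge L-K,\tag{7.4}$$

$$b\in g\mathcal F\quad\Longrightarrow\quad(b\cdot y)\ge|v|-2K_0.\tag{7.5}$$

For (7.4), use (4.2) and (4.1) to get

$$(b\cdot v')_v=(b\cdot v')-(b\cdot v)\ge|v'|-\delta-|v|\ge L-2K_1-\delta .$$

Replacing $v,v'$ by $g,gs$ costs at most $2K_1$. For (7.5), apply (4.1) to $(b\cdot g)\ge|v|-K_1-K_0$ and $(g\cdot y)\ge|v|-K_1$.

Number the copies in order, and keep those whose number is a multiple of $M_1=M+3K_0+1$. Let $g'_1,\dots,g'_r$ be the associated points, so that $r=\lfloor\chi(u(x,y))/M_1\rfloor$. By (7.4), all their fronts contain $y$. By (7.5), none contains $x$. Two consecutive retained copies are at least $M+3K_0$ apart, so (7.4) and (7.5) give $g'_1\ll\dots\ll g'_r$.

Let $J$ be the number of these points which are opened by $\gamma'$. Lemma 7.2 gives

$$\mathbb E[\lambda^J]\le(1-\varepsilon_1(1-\lambda))^{r-1}.\tag{7.6}$$

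This is trivially true when $r=0$.

*Step 4: conclusion.* The path $\gamma\gamma'$ opens $g_1,\dots,g_{i-D}$ and the $J$ new points. The new points are visited by $\gamma'$. If $i-D\ge2$, they therefore lie in $g_{i-D}\mathcal F$, and by Lemma 6.1(iii) their fronts are contained in $g_{i-D}\mathcal F\subset g_{i-D-1}\mathcal D$. Omitting $g_{i-D}$, we obtain a chain. In all cases,

$$\ell(\gamma\gamma')\ge i-D-1+J .$$

By Hölder's inequality, the expectation in the statement is at most

$$e^{-\theta j}\,e^{\theta(j-i+1)}\,\mathbb P[\gamma'\text{ free for }\gamma]^{1/3}\ \mathbb E[e^{3\theta D}]^{1/3}\ \mathbb E[e^{-3\theta J}]^{1/3}.$$

Choose $\theta>0$ such that $e^{3\theta}(1-\varepsilon_1)\le1$ and $3\theta<c$, with $c$ as in (7.3). The result follows from (7.2), (7.3) and (7.6). □

7.3. *The resolvent series.* Fix $\theta,\beta$ as above, and then $\alpha$ as in Lemma 5.2. For a path $\gamma$ ending at $x$, set

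$$V(\gamma)=G(x,e)\,e^{\alpha|x|-\theta\ell(\gamma)}.$$

Let $\mathcal B$ be the space of functions $f$ on the set of paths such that $\|f\|=\sup|f|/V<+\infty$. Define

$$Tf(\gamma)=\sum_{\gamma'\text{ free for }\gamma}w(\gamma')f(\gamma\gamma').$$

Proposition 7.3, Lemma 5.3 with $\varphi=e^{-\beta\chi}$, and Lemma 5.2 show that $TV\le CV$. Thus $T$ is bounded on $\mathcal B$.

PROPOSITION 7.4. *There exists $\eta>0$ such that $\Phi$ and all the series $\Psi_{x,y}$ converge at $((1+\eta)R,\,(1+\eta)Y(R))$.*

PROOF. Notice that $Y(R)\le G(s,s)<+\infty$. The indicator $f_y$ of the paths ending at $y$ belongs to $\mathcal B$, since $\ell\le|y|$ on these paths.

Split a path from $x$ to $y$ at $k$ uncovered times. A time which is uncovered in a path is uncovered in every initial portion containing it. So each of the $k+1$ pieces is free for the concatenation of the preceding ones. Identifying $x$ with the path having no step, we get

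$$\sum_{\gamma:x\to y}w(\gamma)\binom{N(\gamma)}k\le T^{k+1}f_y(x).$$

For $0<\varepsilon<1/\|T\|$, it follows that

$$\sum_{\gamma:x\to y}w(\gamma)(1+\varepsilon)^{N(\gamma)}\le\sum_{k\ge0}\varepsilon^kT^{k+1}f_y(x)<+\infty .$$

Take $(1+\eta)^3=1+\varepsilon$. By (6.2) and the bijection of Proposition 6.3, the left member dominates $\Psi_{x,y}((1+\eta)R,(1+\eta)Y(R))$. Finally, $\Phi$ is a part of $\Psi_{s,s}$. □

**8. Proofs of Theorems A, B, C.**

8.1. *The branch point.* Set $\xi_0=Y(R)$. Subscripts on $\Phi$ denote partial derivatives.

LEMMA 8.1. *At $(R,\xi_0)$ we have $\Phi_\xi=1$, $\Phi_z>0$ and $\Phi_{\xi\xi}>0$.*

PROOF. By Proposition 7.4, $\Phi$ and $\Psi_{e,e}$ are holomorphic near this point. If $\Phi_\xi\neq1$, the implicit function theorem extends $Y$ holomorphically to a neighborhood of $R$. Then $G(e,e|z)=\Psi_{e,e}(z,Y(z))$ extends too, contrary to Pringsheim's theorem. So $\Phi_\xi=1$.

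Some skeleton counted by $\Phi$ therefore has a cut, and $\Phi_z>0$. If $\Phi_{\xi\xi}$ vanished, $\Phi$ would be affine in $\xi$, and we would have $\xi_0=\Phi(R,0)+\xi_0$. But the loop with no step gives $\Phi(R,0)\ge1$. □

8.2. *Neighboring measures.* The skeletons and the set $\mathcal F$ do not depend on the weights. So Proposition 6.3 holds for every $\tilde\mu\in\mathcal P(\Sigma)$, with series $\tilde Y,\tilde\Phi,\tilde\Psi_{x,y}$.

The last two are power series with nonnegative coefficients in $\xi$ and in the variables $z\tilde\mu(g)$, $g\in\Sigma$. By Proposition 7.4, they converge in a polydisc whose interior contains the point defined by $(\mu,R,\xi_0)$.

LEMMA 8.2. *For $\tilde\mu$ close to $\mu$, the radius $\tilde R$ and the number $\tilde Y(\tilde R)$ are real analytic functions of $\tilde\mu$, and the conclusion of Lemma 8.1 holds for $\tilde\Phi$ at $(\tilde R,\tilde Y(\tilde R))$.*

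PROOF. Consider the system $\tilde\Phi=\xi$, $\tilde\Phi_\xi=1$. Its Jacobian in $(z,\xi)$ at $(\mu,R,\xi_0)$ is $\Phi_z\Phi_{\xi\xi}\ne0$. So it has a positive solution $(z_1,\xi_1)$ near $(R,\xi_0)$, which is real analytic in $\tilde\mu$. We must identify it with $(\tilde R,\tilde Y(\tilde R))$.

By strict convexity, $\tilde\Phi(z_1,\xi)\ge\xi$ for all $\xi\ge0$, with equality only at $\xi_1$. Let $Y_n$ be the sum of the terms of degree at most $n$ of $\tilde Y$ at $z_1$. A content has fewer steps than the loop containing it, so $Y_{n+1}\le\tilde\Phi(z_1,Y_n)$. As $Y_0=1\le\xi_1$, induction gives $Y_n\le\xi_1$. Thus $\tilde Y(z_1)$ is a finite fixed point, and it equals $\xi_1$. The Green function of $\tilde\mu$ is then finite at $z_1$.

For $r>z_1$, we have $\tilde\Phi(r,\xi)>\xi$ for all $\xi\ge1$. So $\tilde Y(r)=+\infty$, and the Green function diverges at $r$. Hence $\tilde R=z_1$. □

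8.3. *End of the proofs.* We treat $\mu$ and its neighbors together, and drop the tildes.

Since $\Phi_z\ne0$, the equation $\xi=\Phi(z,\xi)$ is equivalent near $(R,\xi_0)$ to $z=\zeta(\xi)$, where $\zeta$ is holomorphic and

$$\zeta(\xi_0)=R,\qquad\zeta'(\xi_0)=0,\qquad\zeta''(\xi_0)=-\Phi_{\xi\xi}/\Phi_z<0 .$$

We can therefore write $1-\zeta(\xi)/R=t^2$, where $t$ is a local holomorphic coordinate which is real and decreasing for real $\xi$. Let $\xi=h(t)$ be its inverse, so that $h'(0)<0$. Since $Y(r)<\xi_0$ for $r<R$, we get $Y(z)=h(\sqrt{1-z/R})$ near $R$. As $Y$ is a series in $z^q$, this also describes it near the points $z$ with $z^q=R^q$.

Now let $|z|=R$ and $z^q\ne R^q$. All the loops at $s$ with at most $\kappa$ steps are contained in $\mathcal F$. So the exponents occurring in $Y$ have greatest common divisor $q$, and $|Y(z)|<\xi_0$. Hence

$$|\Phi_\xi(z,Y(z))|\le\Phi_\xi(R,|Y(z)|)<1,$$

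and the implicit function theorem extends $Y$ to a neighborhood of $z$. By compactness, $Y$ extends to a domain $\Delta$ as in Theorem A. If $R_1$ is close to $R$, then $(z,Y(z))$ stays in the common domain of convergence of the $\Psi_{x,y}$. This extends every $G(x,y|\cdot)$ to $\Delta$, with

$$g_{x,y}(t)=\Psi_{x,y}\big(R(1-t^2),h(t)\big).$$

There is a path from $x$ to $y$ which follows $\sigma\bar\sigma$ from $e$. Its skeleton has a cut, so $\partial_\xi\Psi_{x,y}(R,\xi_0)>0$, and $g'_{x,y}(0)<0$. Theorem A is proved.

Finally, $G(x,y|\omega z)=\omega^{j(x,y)}G(x,y|z)$ when $\omega^q=1$. We apply the transfer theorem for finitely many singularities on the circle of convergence [Flajolet and Sedgewick (2009), Theorem VI.5]. For $n$ in the class $j(x,y)$, the $q$ singularities contribute equally. The even powers of $\sqrt{1-z/R}$ are polynomials and do not contribute. The $n$th coefficient of $(1-z/R)^{k+1/2}$ is $R^{-n}n^{-k-3/2}$ times an asymptotic series in $1/n$. This gives Theorem B, with

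$$c_0=-\frac{q\,g'_{x,y}(0)}{2\sqrt\pi}>0 .$$

The argument applies to all the measures of Lemma 8.2, so Theorem C is proved as well. □
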